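\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bX}{\mathbf X}
\newcommand{\bP}{\mathbf P}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hX}{\widehat X}
\newcommand{\tK}{\widetilde K}
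\newcommand{\Lot}{\otimes^{\mathbf L}}
\newcommand{\sEnd}{\mathcal E\!nd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}

\title{Vanishing theorems for symplectic resolutions in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use Frobenius-constant quantizations to prove vanishing theorems in every odd characteristic. Let $X$ be a restricted symplectic variety which is projective over an affine variety and satisfies $H^1(\OO_X)=H^2(\OO_X)=0$. We show that Kodaira vanishing holds on $X$. If $X$ is a semismall resolution, we show that Grauert--Riemenschneider vanishing holds as well. No lifting or Frobenius splitting is assumed. The method also gives Kodaira vanishing on $T^*(G/P)$ in all characteristics.
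\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>2$. We consider projective morphisms $\pi:X\to Y$, where $Y$ is an affine variety and $X$ is a smooth variety of dimension $2n$ with a symplectic form $\omega$. If $\pi$ is birational and $Y$ is normal, then $\pi$ is called a \emph{symplectic resolution}. It is \emph{semismall} if $\dim X\times_YX=2n$.

In characteristic zero, the theory of symplectic resolutions begins with the vanishing theorems of Grauert--Riemenschneider and Kodaira. As the canonical bundle is trivial, they say that neither $\OO_X$ nor an ample line bundle has higher cohomology. Both theorems are false for general varieties in characteristic $p$ \cite{HK,Ray}. For symplectic resolutions they are usually obtained by spreading out from characteristic zero, which excludes an unspecified finite set of primes, or by constructing a Frobenius splitting in a particular example \cite{KLT,KT}.

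Vanishing in low degrees is also the input to Bezrukavnikov and Kaledin's construction of Frobenius-constant quantizations \cite{BK}. The other input is a \emph{restricted structure}, that is, a section $[\eta]$ of $\Omega^1_X/d\OO_X$ with $d[\eta]=\omega$. One exists whenever $\omega$ is exact, for instance if $\mathbb G_m$ acts on $X$ and scales $\omega$ with weight prime to $p$. We show that the quantizations built from these inputs in turn prove vanishing in all degrees.

\begin{theorem}\label{thm:GR}
Let $\pi:X\to Y$ be a semismall symplectic resolution with a restricted structure. If $H^1(X,\OO_X)=H^2(X,\OO_X)=0$, then
\[H^i(X,\OO_X)=0\quad\text{for all }i>0.\]
In particular, $Y$ is Gorenstein and $\pi$ is a rational resolution.
\end{theorem}

Semismallness is automatic for smooth reductions from characteristic zero; see Remark \ref{rem:semismall}. For ample line bundles, $\pi$ need be neither semismall nor birational.

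\begin{theorem}\label{thm:kodaira}
Let $X$ be a restricted symplectic variety, projective over an affine variety, with $H^1(X,\OO_X)=H^2(X,\OO_X)=0$. Then for every ample line bundle $L$,
\[H^i(X,L)=0\quad\text{for all }i>0.\]
\end{theorem}

In contrast to the theorem of Deligne, Illusie and Raynaud \cite{DI}, these results involve no lifting and no inequality between $p$ and $n$. Nor do their hypotheses imply that $X$ is Frobenius split: they hold for the minimal resolution of $z^2+x^3+y^5=0$ in characteristic $3$. We do not know whether the assumption on $H^1$ and $H^2$ can be removed in general. For cotangent bundles of flag varieties, the proof of Theorem \ref{thm:kodaira} does not need it, and it also works for $p=2$.

\begin{theorem}\label{thm:flag}
Let $G$ be a reductive group over an algebraically closed field of any positive characteristic, $P$ a reduced parabolic subgroup, and $L$ an ample line bundle on $G/P$. Then
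\[H^i(G/P,\operatorname{Sym}^mT_{G/P}\otimes L)=0\quad\text{for all }i>0,\ m\ge0.\]
\end{theorem}

In good characteristic, Theorem \ref{thm:flag} is due to Kumar, Lauritzen and Thomsen \cite{KLT}.

The proofs rest on the following fact. Near a fiber of $\pi$, a quantization is a deformation of $X$ whose generic fiber is Morita equivalent to the Frobenius twist $X'$. Since $X'$ is another copy of $X$, the process can be repeated. Applied to the self-intersection of the diagonal, it carries vanishing for $L^p$ to vanishing for $L$. Theorem \ref{thm:kodaira} then follows by descending induction, as in Raynaud's argument in \cite{DI}.

That induction says nothing about $L=\OO_X$. For Theorem \ref{thm:GR}, we measure the failure of vanishing by a complex on $X\times_YX$. Repeated quantization destroys the parts of its homology of dimension less than $2n$. On a component of dimension $2n$, each step divides differences of first Chern classes by $p$, so a sheaf there cannot survive all twists by an ample line bundle. This argument is modeled on Mundinger's theorem that a quantizable line bundle on a smooth restricted Lagrangian subvariety has a prescribed restricted Chern class \cite[\S4]{Mun}. One summand of our complex is the kernel with which Kaledin tests for tilting generators in large characteristic \cite{Kal08}. He shows that it vanishes by means of a twistor deformation, for which we substitute the iteration.

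\section{Quantization near a fiber}

\subsection{Notation}

Fix a closed point $y\in Y$. By an \emph{extension} $K$ we mean an algebraically closed field with an embedding of $k$. Let $R_K$ be the completed local ring of $Y_K$ at $y$, and let $S_K$ be that of $(Y\times Y)_K$ at $(y,y)$. Set
\[\hX_K=X\times_Y\Spec R_K,\qquad P_K=(X\times X)\times_{Y\times Y}\Spec S_K.\]
These schemes are regular. We have projections $p_1,p_2:P_K\to\hX_K$ and a diagonal $\Delta:\hX_K\to P_K$, and we write $\OO_\Delta=\Delta_*\OO$. A prime denotes the Frobenius twist over $K$, and $F$ denotes the relative Frobenius. Set
\[\bX=\hX'_K\times_{R'_K}\Spec R'_K[[h]],\qquad \bP=P'_K\times_{S'_K}\Spec S'_K[[h]].\]
These are also regular, and all their closed points lie on $h=0$.

Let $\tK$ be an algebraic closure of $K((h))$. We make it an extension through
\[k\to K\xrightarrow{a\mapsto a^p}K\subset\tK,\]
so that $X'_K\otimes_K\tK=X_{\tK}$. There are natural maps $\hX_{\tK}\to\bX$ and $P_{\tK}\to\bP$, which are flat by the local criterion of flatness. For a coherent sheaf $\cF$ on $\bX$ or $\bP$, we write $\cF_0=\cF/h\cF$, and we write $\widetilde\cF$ for the pullback to $\hX_{\tK}$ or $P_{\tK}$.

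\begin{definition}
A \emph{split quantization} of $\hX_K$ is a coherent $\OO_{\bX}$-algebra $\cA$ without $h$-torsion, together with algebra isomorphisms
\[\cA_0\cong F_*\OO_{\hX_K},\qquad\widetilde\cA\cong\sEnd(E),\]
where $E$ is a vector bundle on $\hX_{\tK}$.
\end{definition}

The algebra $\cA$ is locally free of rank $p^{2n}$, so $E$ has rank $p^n$. On $\bP$ we put $\cB=\cA^{op}\boxtimes\cA$. Then
\[\cB_0=F_*\OO_{P_K},\qquad\widetilde\cB=\sEnd(\EE),\quad\text{where }\EE=E^\vee\boxtimes E.\]
The sheaf $\Delta_*\cA$ is both a left and a right $\cB$-module. In either role, it reduces to $\OO_\Delta$ modulo $h$ and corresponds to $\OO_\Delta$ under the Morita equivalence given by $\EE$.

\subsection{Existence of split quantizations}

We recall what we need about Frobenius-constant quantizations. Such a quantization $\OO_h$ is a locally free $\OO_{X'}[[h]]$-algebra deforming $F_*\OO_X$. It has a class $\rho(\OO_h)\in H^1_{\acute et}(X',\OO^\times/\OO^{\times p})$, which maps to $\Br(X')$. Assume that $X$ is restricted and that $H^2(X,\OO_X)=0$.

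\begin{enumerate}
\item[(Q1)] There is a Frobenius-constant quantization $\OO_h$ such that $\rho(\OO_h)$ maps to zero in $\Br(X')$.
\end{enumerate}

If also $H^3(X,\OO_X)=0$, then \cite{BK} provides one with $\rho=0$; see also \cite[\S1.4]{BV}. In general, \cite{BKTV} constructs an $\OO_{X'}[[h]]$-linear sheaf of categories deforming the category of quasicoherent sheaves on $X$, which on affine open sets consists of modules over the quantization with $\rho=0$. As $H^2(X,\OO_X)=0$, the object $\OO_X$ deforms. Its sheaf of endomorphisms gives a quantization for which the Brauer class of $\rho$ is Zariski locally trivial. Since $X'$ is regular, this class is trivial.

\begin{enumerate}
\item[(Q2)] Let $\OO_h$ be as in (Q1), and suppose that $[\eta]$ is represented by a global $1$-form $\eta$. Let $D_{\eta,h}$ be the central reduction of the $h$-completed Rees algebra of crystalline differential operators on $X$ along the graph of $\eta'$ in $T^*X'$. Then
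\[(\OO_h\otimes D_{\eta,h}^{op})[h^{-1}]\cong\sEnd(V)[h^{-1}]\]
for a locally free $\OO_{X'}[[h]]$-module $V$, and both factors on the left become Azumaya after inverting $h$ \cite[Theorem 1]{BV}.
\end{enumerate}

To split $D_{\eta,h}$ near a fiber we use the Cartier operator $C$. Arguments of this type are developed by Kubrak and Travkin in \cite{KuT}.

\begin{lemma}\label{lem:cartier}
Suppose $H^1(X,\OO_X)=H^2(X,\OO_X)=0$. Then every $1$-form on $\hX'_K$ is the $p$-curvature of a flat connection on $\OO_{\hX_K}$.
\end{lemma}

\begin{proof}
Let $M$ be the module of closed $1$-forms on $\hX_K$, and let $M'$ be the module of $1$-forms on $\hX'_K$. Both are finite over $(R'_K,\mm)$. The $p$-curvature of $d+a$ is $u(a)-C(a)$, where $u(a)=a'$. The map $C:M\to M'$ is linear, and $u$ is $p$-linear.

The sequence $0\to\OO_{X'}\to F_*\OO_X\to F_*d\OO_X\to0$ gives $H^1(X,d\OO_X)=0$, so $C$ is surjective. For $j\ge1$ we have $u(\mm^jM)\subseteq\mm^{j+1}M'$. Hence $u-C$ is surjective on the $j$th graded piece of the $\mm$-adic filtration. For $j=0$ it is a homomorphism of vector groups over $K$ with surjective differential, so it is again surjective. The lemma follows by completeness.
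\end{proof}

\begin{proposition}\label{prop:split}
If $X$ is restricted and $H^1(X,\OO_X)=H^2(X,\OO_X)=0$, then $\hX_K$ has a split quantization for every extension $K$.
\end{proposition}

\begin{proof}
As $H^1(X,d\OO_X)=0$, the class $[\eta]$ is represented by a global form. Apply (Q1) and (Q2) to $X_K$. By Grothendieck's existence theorem, the algebras $\OO_h$ and $D_{\eta,h}$ and the isomorphism in (Q2) algebraize over $\OO(Y'_K)[[h]]$. Let $\cA$ be the pullback of $\OO_h$ to $\bX$.

Then $\widetilde\cA$ is Morita equivalent to the restriction of the Azumaya algebra of differential operators to the graph of $h^{-p}\eta'$. Apply Lemma \ref{lem:cartier} to $X_K\otimes_K\tK$, whose Frobenius twist is $X_{\tK}$. It gives a line bundle with a flat connection of $p$-curvature $h^{-p}\eta'$. The Frobenius pushforward of this line bundle is a module of rank $p^{2n}$ over an Azumaya algebra of rank $p^{4n}$, so it is a splitting bundle.
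\end{proof}

\section{Kodaira vanishing}

\subsection{The self-intersection of the diagonal}

For a line bundle $L$ on $X$, define
\[HH_K(L)=R\Gamma\bigl(P_K,\ \OO_\Delta\Lot\OO_\Delta\otimes p_1^*L\bigr).\]
We grade this complex cohomologically. The composition
\[\OO_\Delta=\OO_{P_K}\Lot\OO_\Delta\to\OO_\Delta\Lot\OO_\Delta\to\OO_\Delta\]
is the identity, so $R\Gamma(\hX_K,L)$ is a direct summand of $HH_K(L)$. By flat base change,
\begin{equation}\label{eq:summand}
HH_K(L)\in D^{\le0}\quad\Longrightarrow\quad(R^i\pi_*L)_y=0\text{ for all }i>0.
\end{equation}
The condition on the left does not depend on $K$, because $S_k\to S_K$ is faithfully flat.

\begin{proposition}\label{prop:descent}
Suppose that $\hX_k$ has a split quantization. If $L$ is ample, then $HH_k(L)\in D^{\le0}$. This holds also for $p=2$.
\end{proposition}

\begin{proof}
The complex $\OO_\Delta\Lot\OO_\Delta$ has finitely many cohomology sheaves. They lie in degrees $\le0$ and are coherent sheaves on the diagonal. By Serre vanishing, $HH_k(L^{p^e})\in D^{\le0}$ for large $e$. It therefore suffices to show that $HH_k(L^p)\in D^{\le0}$ implies $HH_k(L)\in D^{\le0}$.

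Take $K=k$ and set
\[Q=R\Gamma\bigl(\bP,\ (\Delta_*\cA\Lot_\cB\Delta_*\cA)\otimes p_1^*L'\bigr).\]
This is a bounded above complex of $S'_K[[h]]$-modules with finitely generated cohomology. The sheaves $\cB$ and $\Delta_*\cA$ have no $h$-torsion, and $F^*L'=L^p$. Hence the derived reduction of $Q$ modulo $h$ is $HH_K(L^p)$. By Nakayama's lemma, $Q\in D^{\le0}$. On the other hand, flat base change and the Morita equivalence give
\[Q\otimes_{S'_K[[h]]}S_{\tK}\cong HH_{\tK}(L).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kodaira}]
Apply Propositions \ref{prop:split} and \ref{prop:descent} and the implication \eqref{eq:summand} at every closed point of $Y$.
\end{proof}

\subsection{Flag varieties}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
We may assume that $G$ is semisimple and simply connected. Let $X=T^*(G/P)$, let $Y=\Spec\Gamma(X,\OO_X)$, and let $y$ be the vertex. The variety $Y$ is finite over $\mathfrak g^*$, and $\hX_K$ is the base change of $X$ to the completion of $\mathfrak g^*_K$ at $0$. The cohomology of $L$ on $X$ is a finitely generated graded module, so it suffices to prove vanishing at $y$. By Proposition \ref{prop:descent}, it suffices to find a split quantization.

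Take for $\cA$ the Rees algebra of the crystalline differential operators $D_{G/P}$. The algebra $D_{G/P}$ is Azumaya on $X'$ \cite[Theorem 2.2.3]{BMR}, and $\widetilde\cA$ is obtained from it by a dilation of the cotangent fibers. Thus we must show that $D_{G/P}$ splits on $\hX'_K$, for any extension $K$.

First let $P$ be a Borel subgroup $B$. The following argument is well known in good characteristic; compare \cite[\S5]{BMR}. Let $M$ be the line bundle on $G/B$ whose sections form the Steinberg module $St$. Then $F_*M\cong St\otimes\OO$, and $St$ is a simple $\mathfrak g$-module \cite[II.3.18--19]{Jan}. The algebra $D_M$ of differential operators on $M$ is Morita equivalent to $D_{G/B}$, and its restriction to the zero section is $\sEnd(F_*M)$. The restriction map
\[\Gamma(\hX'_K,D_M)\to\End(St)\]
is surjective, since it is already surjective on the image of $U(\mathfrak g)$. Its source is finite over a complete local ring, so a primitive idempotent of $\End(St)$ lifts to an idempotent $e$. The bundle $D_Me$ has rank $p^{\dim G/B}$ and therefore splits $D_M$.

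For general $P$, let $W=G/B\times_{G/P}T^*(G/P)$. It maps to both cotangent bundles, compatibly with the maps to $\mathfrak g^*$. The pullbacks of $D_{G/B}$ and $D_{G/P}$ to $W'$ are Morita equivalent \cite[Proposition 3.7]{BB}. Since $W\to T^*(G/P)$ has Zariski local sections, $D_{G/P}$ splits Zariski locally on $\hX'_K$. As $\hX'_K$ is regular, it splits globally.
\end{proof}

\section{Iterated quantization of vector bundles}

For the rest of the paper, $\pi$ is a semismall restricted symplectic resolution. Until the proof of Theorem \ref{thm:GR} is complete, we assume $H^1(X,\OO_X)=H^2(X,\OO_X)=0$. We choose a split quantization $(\cA,E)$ for each extension $K$.

\subsection{Rigid bundles}

\begin{definition}
A nonzero vector bundle $T$ on $\hX_K$ is \emph{rigid} if
\[\Ext^1(T,T)=\Ext^2(T,T)=0.\]
\end{definition}

By assumption, $\OO$ is rigid. Let $T$ be any rigid bundle. As $\Ext^2(T,T)=0$, it deforms to all orders in $h$. By Grothendieck's existence theorem, there is a locally projective left $\cA$-module $\cT$ with $\cT_0=F_*T$. Define a vector bundle $\Phi T$ on $\hX_{\tK}$ by
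\[\widetilde\cT\cong E\otimes\Phi T.\]
The module $H^i(\sEnd_\cA\cT)/h$ embeds in $\Ext^i(T,T)$, and $\sEnd_\cA\cT$ pulls back to $\sEnd(\Phi T)$. By Nakayama's lemma and flat base change, $\Phi T$ is again rigid.

\subsection{A complex which obstructs vanishing}

Let $T$ be rigid on $\hX_K$. Put
\[\TT=T^\vee\boxtimes T,\qquad\Lambda=\End_{P_K}(\TT),\qquad N=\tau_{\ge1}R\Gamma(P_K,\TT\otimes\OO_\Delta).\]
Thus $\Lambda$ is a finite $S_K$-algebra, and $N$ is a complex of left $\Lambda$-modules with cohomology $\Ext^{>0}(T,T)$. Let $\DD$ be Grothendieck duality over $S_K$, taken with respect to the pullback of the dualizing complex of $Y\times Y$ over $k$. Define
\begin{align*}
\cC(T)&=\operatorname{Cone}\bigl(\Hom(\TT,\OO_\Delta)\Lot_\Lambda\TT\to\OO_\Delta\bigr),\\
\cD(T)&=\DD N\Lot_\Lambda\TT,\\
\cK(T)&=\cC(T)\oplus\cD(T).
\end{align*}
These complexes lie in $D^{\le0}$ and have coherent cohomology. We write $\cH_i(T)$ for the cohomology sheaf of $\cK(T)$ in degree $-i$.

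\begin{lemma}\label{lem:criterion}
If there is a rigid bundle $T$ with $\cH_i(T)=0$ for all $i\le4n$, then $(R^j\pi_*\OO_X)_y=0$ for all $j>0$.
\end{lemma}

\begin{proof}
We first show that $N=0$. The canonical bundle of $X$ is trivial, so
\[\DD R\Gamma(P_K,\TT\otimes\OO_\Delta)\cong\RHom(\TT,\OO_\Delta[2n]).\]
Hence the dual of the truncation map $R\Gamma(\TT\otimes\OO_\Delta)\to N$ is an element of
\[\Hom_{D(\Lambda^{op})}\bigl(\DD N,\RHom(\TT,\OO_\Delta[2n])\bigr)=\Hom\bigl(\cD(T),\OO_\Delta[2n]\bigr).\]
This group is zero, because $\cD(T)\in D^{<-2n}$. By biduality, the truncation map is zero in $D(S_K)$. It is surjective on cohomology, so $N=0$.

Thus $\TT\otimes\OO_\Delta$ has no higher cohomology. The object $\Hom(\TT,\OO_\Delta)\Lot_\Lambda\TT$ is represented by a complex of sums of copies of $\TT$ in degrees $\le0$. So the functor $R\Gamma(-\Lot\OO_\Delta)$ takes it into $D^{\le0}$. The same functor takes $\cC(T)\in D^{<-4n}$ into $D^{\le0}$, since $\dim P_K=4n$. It follows that $HH_K(\OO)\in D^{\le0}$, and \eqref{eq:summand} applies.
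\end{proof}

Let $Z_K=\hX_K\times_{R_K}\hX_K\subseteq P_K$. By semismallness, $\dim Z_K=2n$. For a closed subscheme $W\subseteq P'_K$, we write $W[[h]]$ for its preimage in $\bP$.

\begin{lemma}\label{lem:family}
Let $T$ be rigid on $\hX_K$.
\begin{enumerate}
\item The sheaves $\cH_i(T)$ are supported on $Z_K$. They vanish over the dense open subset of $\Spec R_K$ where $\pi$ is an isomorphism.
\item For a line bundle $L$, we have $\cH_i(T\otimes L)\cong\cH_i(T)\otimes(L^{-1}\boxtimes L)$.
\item There is a bounded above complex $\cK_h$ on $\bP$, with coherent cohomology supported on $Z'_K[[h]]$, such that
\[\cK_h\Lot\OO_{\bP}/h\cong F_*\cK(T),\qquad\widetilde{\cK_h}\cong\cK(\Phi T)\otimes\EE.\]
\end{enumerate}
\end{lemma}

\begin{proof}
As $S_K$-modules, $\Hom(\TT,\OO_\Delta)$ and the cohomology of $N$ are supported on the diagonal $\Spec R_K\subseteq\Spec S_K$. Where $\pi$ is an isomorphism, $N$ vanishes, and $\cC(T)$ vanishes by Morita theory. This proves (1). Twisting $T$ by $L$ changes none of $\Lambda$, $\Hom(\TT,\OO_\Delta)$ and $N$, which proves (2).

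For (3), let $\TT_h=\cT^\vee\boxtimes\cT$, a locally projective left $\cB$-module. Consider the three sheaves
\[\sEnd_\cB(\TT_h),\qquad\mathcal Hom_\cB(\TT_h,\Delta_*\cA),\qquad\Delta_*\cA\otimes_\cB\TT_h.\]
They have no $h$-torsion. Their reductions modulo $h$ are the Frobenius pushforwards of $\sEnd(\TT)$, $\Delta_*\sEnd(T)$ and $\Delta_*\sEnd(T)$. Each reduction has $H^1=0$, by rigidity and the K\"unneth formula. Hence $H^1$ of each of the three sheaves vanishes, and $H^0$ commutes with reduction modulo $h$.

Let $\Lambda_h$ and $B_h$ be the global sections of the first two sheaves, and let $N_h$ be $\tau_{\ge1}R\Gamma$ of the third. By the preceding paragraph, their derived reductions modulo $h$ are $\Lambda$, $\Hom(\TT,\OO_\Delta)$ and $N$. By flatness and Morita equivalence, their base changes to $S_{\tK}$ are the corresponding objects for $\Phi T$.

Let $\DD_h$ be duality over $S'_K[[h]]$ with respect to the pullback of the dualizing complex of $S'_K$. It commutes with both base changes. Moreover, duality over $S'_K$ agrees with duality over the finite $S'_K$-algebra $S_K$. Therefore
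\[\cK_h=\operatorname{Cone}\bigl(B_h\Lot_{\Lambda_h}\TT_h\to\Delta_*\cA\bigr)\oplus\bigl(\DD_hN_h\Lot_{\Lambda_h}\TT_h\bigr)\]
has the required properties.
\end{proof}

\section{Grauert--Riemenschneider vanishing}

We now find a bundle satisfying the hypothesis of Lemma \ref{lem:criterion}. Fix an ample line bundle $L$ on $X$, and polarize $P_K$ by
\[H=L^2\boxtimes L.\]
The asymmetry of $H$ will be used at the end of the proof. We polarize $P'_K$ and $\bP$ by $H'$. For a coherent sheaf $\cF$ supported on $Z_K$, let $[\cF]$ denote its cycle in dimension $2n$.

We will use Kunz's formula \cite{Kun}: if a point $x$ of $P_K$ or of $\Spec R_K$ has closure of dimension $d$, then
\begin{equation}\label{eq:kunz}
[\kappa(x):\kappa(x)^p]=p^d.
\end{equation}

\subsection{Degrees}

Let $\cF$ be a coherent sheaf on $P_K$ with support of dimension at most $d$. The module $\bigoplus_{b\ge0}\Gamma(\cF\otimes H^b)$ over the section ring of $H$ has dimension at most $d+1$. Define $\deg_d\cF$ to be its Hilbert--Samuel multiplicity in dimension $d+1$ at the maximal graded ideal. By the associativity formula, $\deg_d\cF$ is the sum of the lengths of $\cF$ at the $d$-dimensional components of its support, each weighted by a positive integer depending only on the component. Thus $\deg_d$ is additive, and it vanishes exactly when $\dim\cF<d$. Using \eqref{eq:kunz}, we also get
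\begin{equation}\label{eq:degree}
\deg_d(\cF\otimes V)=\rk(V)\deg_d\cF,\qquad\deg_d(F_*\cF)=p^d\deg_d\cF
\end{equation}
for any vector bundle $V$.

\begin{lemma}\label{lem:semicontinuity}
Let $\cF$ be a coherent sheaf on $\bP$.
\begin{enumerate}
\item If $\dim\cF_0\le d$, then $\dim\widetilde\cF\le d$ and $\deg_d\widetilde\cF\le\deg_d\cF_0$.
\item If all associated points of $\cF$ have codimension $2n$, then the same is true of $\widetilde\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\bigoplus_{b\ge b_0}\Gamma(\cF\otimes H'^b)$. For large $b_0$, the modules $M/hM$ and $M\otimes S_{\tK}$ are the corresponding modules for $\cF_0$ and $\widetilde\cF$. Omitting finitely many degrees does not change $\deg_d$. Let $\mathfrak n$ be the maximal graded ideal in the section ring of $P'_K$. Then $M/\mathfrak n^jM$ is a finite $K[[h]]$-module, and its rank is at most the dimension of its reduction modulo $h$. This inequality of Hilbert--Samuel functions gives (1).

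On a regular scheme, a point $x$ of codimension $j$ is associated to $\cF$ if and only if $\mathcal Ext^j(\cF,\OO)_x\ne0$. Suppose that $\tilde x$ is associated to $\widetilde\cF$ and has codimension $j$, and let $x\in\bP$ be its image. By flatness, $\mathcal Ext^j(\cF,\OO)_x\ne0$, which forces $\operatorname{codim}x\ge j$. By going down, $\operatorname{codim}x\le j$. So $x$ is associated to $\cF$, and $j=2n$.
\end{proof}

\subsection{The second coefficient of the Hilbert polynomial}

Fix $z<2n$ and put $r=2n-z$. Consider coherent sheaves $\cF$ supported on $Z_K$ whose support has image of dimension at most $z$ in $\Spec R_K$. Define
\[\chi_z(\cF)=\sum_\zeta e(R_K/\zeta)\sum_i(-1)^i\operatorname{length}H^i(P_K,\cF)_\zeta.\]
Here $\zeta$ runs over the primes with $\dim R_K/\zeta=z$, and $e$ is the Hilbert--Samuel multiplicity. The fiber of $Z_K$ over $\zeta$ has dimension at most $r$. So $\chi_z(\cF\otimes H^b)$ is an integer-valued polynomial in $b$ of degree at most $r$. Let
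\[\mu(\cF)\in\tfrac12\mathbb Z\]
be its coefficient of $b^{r-1}/(r-1)!$.

For a line bundle $M$, set
\[\langle M,[\cF]\rangle=\sum_\zeta e(R_K/\zeta)\,\bigl(M\cdot H^{r-1}\cdot[\cF]_\zeta\bigr),\]
where $[\cF]_\zeta$ is the induced $r$-cycle on the fiber over $\zeta$. For any vector bundle $V$ we have
\begin{equation}\label{eq:mu}
\mu(\cF\otimes V)=\rk(V)\,\mu(\cF)+\langle\det V,[\cF]\rangle,\qquad\mu(F_*\cF)=p^{2n-1}\mu(\cF).
\end{equation}
The first formula is Riemann--Roch on the fibers. The second holds because \eqref{eq:kunz} gives $\chi_z(F_*\cF\otimes H'^b)=p^z\chi_z(\cF\otimes H^{pb})$.

\begin{lemma}\label{lem:constant}
Let $\cF$ be a coherent sheaf on $\bP$ without $h$-torsion. Suppose that its support is a union of subschemes $W[[h]]$, where each $W$ is a $2n$-dimensional component of $Z'_K$ with image of dimension at most $z$ in $\Spec R'_K$. Then $[\widetilde\cF]$ is the pullback of $[\cF_0]$ along $P_{\tK}\to P'_K$, and $\mu(\widetilde\cF)=\mu(\cF_0)$.
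\end{lemma}

\begin{proof}
Give $W$ its reduced structure. Then $W[[h]]$ is integral, and its local ring at the generic point of $W$ is a discrete valuation ring with uniformizer $h$. Since $\cF$ has no $h$-torsion, its length along $W[[h]]$ equals the length of $\cF_0$ along $W$. The first claim follows by flat pullback.

Now apply the same argument to $M=\Gamma(\cF\otimes H'^b)$ for large $b$. This module has no $h$-torsion, and it is supported on the preimage of a closed subset of $\Spec S'_K$ of dimension at most $z$. So the $z$-cycle of $M\otimes S_{\tK}$ is the pullback of the $z$-cycle of $M/hM$. Hilbert--Samuel multiplicities do not change under $S'_K\to S_{\tK}$. Hence $\chi_z(\widetilde\cF\otimes H^b)=\chi_z(\cF_0\otimes H'^b)$.
\end{proof}

\subsection{Removing the obstruction}

\begin{proposition}\label{prop:main}
For every $m$ there is an extension $K$ and a rigid bundle $T$ on $\hX_K$ such that $\cH_i(T)=0$ for all $i\le m$.
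\end{proposition}

\begin{proof}
Suppose not. For each rigid bundle $T$, over any extension, let $i(T)\le m$ be the least $i$ with $\cH_i(T)\ne0$. Put $\cH(T)=\cH_{i(T)}(T)$. Let $\cH^<(T)$ be its largest subsheaf of dimension less than $2n$, and let $d(T)$ be the dimension of that subsheaf. Associate to $T$ the quadruple of integers
\[\bigl(-i(T),\ \deg_{2n}\cH(T),\ d(T),\ \deg_{d(T)}\cH^<(T)\bigr),\]
where the last two entries are $(-1,0)$ if $\cH^<(T)=0$. The entries are bounded below, and rigid bundles exist. So there is a lexicographically least quadruple. Call $T$ \emph{minimal} if it attains this quadruple.

\medskip\noindent\emph{Step 1: for minimal $T$, the sheaf $\cH(T)$ is pure of dimension $2n$ and deforms flatly.}

Let $i=i(T)$, and let $\cF$ be the cohomology sheaf of $\cK_h$ in degree $-i$. By Lemma \ref{lem:family}(3) and Nakayama's lemma, $\cK_h\in D^{\le-i}$ and
\[\cF_0\cong F_*\cH(T),\qquad\widetilde\cF\cong\cH_i(\Phi T)\otimes\EE.\]
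In particular $i(\Phi T)\ge i$, and equality holds by minimality.

Let $\cG$ be the quotient of $\cF$ by its $h$-power torsion. Then $\widetilde\cG=\widetilde\cF$, and $\cG_0$ is a quotient of $F_*\cH(T)$. The bundle $\EE$ has rank $p^{2n}$. By \eqref{eq:degree} and Lemma \ref{lem:semicontinuity}(1),
\[p^{2n}\deg_{2n}\cH(\Phi T)\le\deg_{2n}\cG_0\le p^{2n}\deg_{2n}\cH(T).\]
By minimality, both are equalities. Thus the kernel of $F_*\cH(T)\to\cG_0$ has dimension less than $2n$.

Let $\cS\subseteq\cG$ be the largest subsheaf of dimension at most $2n$. Since $\cS$ has no $h$-torsion, $\dim\cS_0<2n$. The associated points of $\cG/\cS$ are generic points of $(2n+1)$-dimensional components of $Z'_K[[h]]$. In particular $\cG/\cS$ has no $h$-torsion, so $\cS_0$ embeds in $\cG_0$. It follows that $\cS_0$ is a subquotient of $F_*\cH^<(T)$. Also, by Lemma \ref{lem:semicontinuity}(2),
\[\cH^<(\Phi T)\otimes\EE\subseteq\widetilde\cS.\]
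Suppose that $d=d(T)\ge0$. Then Lemma \ref{lem:semicontinuity}(1) gives $d(\Phi T)\le d$ and
\[\deg_d\cH^<(\Phi T)\le p^{d-2n}\deg_d\cH^<(T)<\deg_d\cH^<(T),\]
contradicting minimality. Therefore $\cH^<(T)=0$.

Consequently $\cF_0\to\cG_0$ is injective and $\cS_0=0$. By Nakayama's lemma, $\cF=\cG$ and $\cS=0$. We conclude that $\Phi T$ is again minimal, that $\cF$ has no $h$-torsion, and that the support of $\cF$ is a union of components $W[[h]]$ with $\dim W=2n$.

\medskip\noindent\emph{Step 2: minimal bundles with the same cycle have the same value of $\mu$.}

Let $T$ be minimal, and let $z$ be the dimension of the image of the support of $\cH(T)$ in $\Spec R_K$. By Lemma \ref{lem:family}(1), $z<2n$. By Step 1, Lemma \ref{lem:constant} applies to $\cF$. It shows that $p^{2n}[\cH(\Phi T)]$ is the pullback of $[F_*\cH(T)]$. So the cycle $[\cH(\Phi T)]$ is determined by $[\cH(T)]$, and $z$ is the same for $\Phi T$ as for $T$. Together with \eqref{eq:mu}, the lemma also gives
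\begin{equation}\label{eq:recursion}
p^{2n}\mu\bigl(\cH(\Phi T)\bigr)+\bigl\langle\det\EE,[\cH(\Phi T)]\bigr\rangle=p^{2n-1}\mu\bigl(\cH(T)\bigr).
\end{equation}

Now let $T$ and $U$ be minimal bundles on the same $\hX_K$ with $[\cH(T)]=[\cH(U)]$. Then $\Phi T$ and $\Phi U$ form another such pair, and they are defined using the same $\EE$. Subtracting the two instances of \eqref{eq:recursion} and iterating, we obtain
\[\mu\bigl(\cH(\Phi^eU)\bigr)-\mu\bigl(\cH(\Phi^eT)\bigr)=\frac{\mu(\cH(U))-\mu(\cH(T))}{p^e}\]
for all $e\ge0$. The left side lies in $\frac12\mathbb Z$. Hence $\mu(\cH(U))=\mu(\cH(T))$.

\medskip\noindent\emph{Step 3: twisting by $L$ changes $\mu$.}

Let $T$ be minimal. By Lemma \ref{lem:family}(2), $U=T\otimes L$ is minimal and has the same cycle. Step 2 and \eqref{eq:mu} give
\begin{equation}\label{eq:zero}
\langle L^{-1}\boxtimes L,[\cH(T)]\rangle=0.
\end{equation}

By the choice of $z$, there is a prime $\zeta$ with $[\cH(T)]_\zeta\ne0$. For any such $\zeta$, the geometric fiber of $Z_K$ has dimension exactly $r=2n-z>0$. This fiber is the square of the geometric fiber of $\pi$. So $r=2f$, where $f\ge1$ is the dimension of the fiber of $\pi$. Each $r$-dimensional component is a product $V_1\times V_2$ with $\dim V_1=\dim V_2=f$. Writing $\ell_j=c_1(p_j^*L)$, we find
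\[(\ell_2-\ell_1)(2\ell_1+\ell_2)^{2f-1}\cdot[V_1\times V_2]=2^{f-1}\binom{2f-1}{f}(L^f\cdot V_1)(L^f\cdot V_2)>0.\]
Since $[\cH(T)]$ is effective, this contradicts \eqref{eq:zero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GR}]
By Proposition \ref{prop:main} and Lemma \ref{lem:criterion}, the sheaves $R^i\pi_*\OO_X$ for $i>0$ vanish at every closed point of $Y$. Thus $R\pi_*\OO_X=\OO_Y$. By duality, the dualizing complex of $Y$ is $R\pi_*\OO_X[2n]=\OO_Y[2n]$, so $Y$ is Gorenstein.
\end{proof}

\subsection{On the hypotheses}

In large codimension, the assumption on $H^1$ and $H^2$ is a depth condition on $Y$. Theorem \ref{thm:GR} therefore gives the following criterion.

\begin{corollary}
Let $\pi:X\to Y$ be a semismall symplectic resolution with a restricted structure. Suppose that $Y$ satisfies Serre's condition $S_4$, and that $R^1\pi_*\OO_X$ and $R^2\pi_*\OO_X$ vanish at all points of codimension at most $6$. Then $\pi$ is a rational resolution, and $Y$ is Cohen--Macaulay.
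\end{corollary}

\begin{proof}
Suppose that $\zeta$ is a generic point of the support of $R^1\pi_*\OO_X\oplus R^2\pi_*\OO_X$, and localize at $\zeta$. As $\zeta$ has codimension at least $7$, semismallness implies that the fiber over $\zeta$ has codimension at least $4$. Removing this fiber does not change $H^i(\OO_X)$ for $i\le2$. The Leray spectral sequence over the punctured spectrum then gives
\[(R^i\pi_*\OO_X)_\zeta\cong H^{i+1}_\zeta(\OO_{Y,\zeta})=0\qquad(i=1,2),\]
a contradiction. So Theorem \ref{thm:GR} applies.
\end{proof}

\begin{remark}\label{rem:semismall}
Suppose that $\pi$ is the special fiber of a projective morphism $\mathfrak X\to\mathfrak Y$ of schemes of finite type over a discrete valuation ring. Suppose that $\mathfrak X$ is smooth and that the generic fiber is a symplectic resolution in characteristic zero. Then $\pi$ is semismall. Indeed, semismallness is equivalent to perversity of $R\pi_*\mathbb Q_\ell[2n]$. It holds on the generic fiber \cite[Lemma 2.11]{Kal06}, and nearby cycles commute with proper pushforward and preserve perversity \cite[\S4]{Ill}.
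\end{remark}

\end{document}
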